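\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Flexibility of open dispersing billiards]{Marked length spectrum flexibility for smooth open dispersing billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the billiard outside of three or more smooth strictly convex obstacles in the plane which satisfy the no-eclipse condition. Its marked length spectrum depends only on the part of the boundary visited by trapped orbits. We prove that it does not determine even this part. Among tables with small obstacles, a $C^\infty$ dense set admit a continuum of isospectral $C^\infty$ tables whose triangular orbits are pairwise non-congruent. More precisely, along any prescribed periodic orbit the jet of the boundary can be varied isospectrally in every direction which preserves the length and the Birkhoff invariants of that orbit.
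\end{abstract}

\maketitle

\section{Introduction}

The lengths of closed orbits of a hyperbolic system know more than one would guess. A long orbit which lingers near a short one records derivatives of the dynamics in an exponentially small correction to its length. For billiards one hopes that such corrections also record the shape of the mirrors. We show that they need not, and we locate the point at which the information runs out.

\subsection{Definitions}

A {\it table} $\cD$ is a collection of $m\ge3$ disjoint compact convex obstacles in $\R^2$, with $C^\infty$ boundaries of positive curvature, such that no line meets three of them (the no-eclipse condition). Let $T$ be the billiard map in their exterior. The {\it trapped set} $\Lambda$ consists of the collisions whose orbits escape in neither direction of time. It is a hyperbolic Cantor set. Every bi-infinite sequence of obstacles without immediate repetitions is the {\it code} of exactly one point of $\Lambda$~\cite{Mor}. The {\it marked length spectrum} assigns to a periodic code the length of its orbit. Two tables are {\it isospectral} if they have the same marked length spectrum.

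Let $\gamma$ be a primitive periodic code. The {\it vertices} of $\gamma$ are its collisions, where a collision and its time reversal count as one. For $d\ge2$ the {\it jet} $J^d_\gamma(\cD)$ lists the position of each vertex, the radius of curvature there, and the first $d-2$ derivatives of this radius with respect to the normal angle. The tangent lines at the vertices are dictated by the reflection law. If there are $q$ vertices, we regard jets as points of an open set $\cJ^d_\gamma\subset\R^{(d+1)q}$.

\subsection{Obstructions to isospectrality}

The return map along $\gamma$ preserves area and has a Birkhoff normal form
$$
(x,y)\mapsto(\mu(xy)x,\ \mu(xy)^{-1}y),\qquad \mu(z)=\mu_0+\mu_1z+\cdots,\quad |\mu_0|<1.
$$
The length $\ell$ of $\gamma$ and the numbers $\mu_0,\dots,\mu_{\lfloor d/2\rfloor-1}$ are smooth functions on $\cJ^d_\gamma$ with independent differentials (Section~\ref{sec_res}). We denote by $\cB^d_\gamma(\cD)$ their common level set through $J^d_\gamma(\cD)$.

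These functions are obstructions to isospectrality. The multiplier $\mu_0$ can be read from the lengths of periodic orbits which approximate a homoclinic orbit of $\gamma$. This idea comes from billiards~\cite{HKS,BDKL}, and Gogolev and Rodriguez Hertz~\cite{GRH} developed it for arbitrary weights over 3-dimensional volume preserving Anosov flows. Florio and Leguil~\cite{FL} proved that the billiard maps of isospectral tables are conjugate on the trapped sets by a Whitney smooth map which respects area. Thus the jet of a table isospectral to $\cD$ lies in $\cB^d_\gamma(\cD)$.

\subsection{Marked length spectrum of open billiards: prior results}

B\'alint, De Simoi, Kaloshin and Leguil~\cite{BDKL} asked how much of the geometry of a table is determined by its marked length spectrum, and whether isospectral tables are isometric. A smooth boundary can be modified freely away from the Cantor set visited by trapped orbits. So for smooth tables the problem is the following.

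\smallskip
{\it Are two isospectral tables congruent along their trapped sets?}
\smallskip

The evidence pointed to a positive answer. For closed negatively curved surfaces this is the theorem of Otal and Croke~\cite{Ot,Cr}. Finamore and Leguil~\cite{FiL} proved rigidity of Sinai billiards from an enriched marked length spectrum. De Simoi, Kaloshin and Leguil~\cite{DKL} proved rigidity for generic analytic tables in which a pair of obstacles has two axes of symmetry, by recovering the Taylor series of the boundary at an orbit of period two. Osterman~\cite{Os} proved that, for three analytic obstacles, two of them and the marked length spectrum determine the third. To our knowledge no isospectral pair which differs along the trapped set was known.

\subsection{Marked length spectrum of open billiards: new results}

Write $e(\theta)=(\cos\theta,\sin\theta)$. Fix points $z_1,\dots,z_m$, no three on a line, and a number $B>1$. Let $\cU_\eps$ be the set of tables whose obstacles have support functions
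$$
\langle z_i,e(\theta)\rangle+\eps f_i(\theta),\qquad \|f_i\|_{C^3}<B,\quad f_i+f_i''>1/B .
$$
This is an open set which contains the table of discs of radius $\eps$ centered at the $z_i$.

\begin{theorem}\label{thm_main}
The following holds for all sufficiently small $\eps$. Let $\gamma$ be a primitive periodic code, let $d\ge2$ and let $\cV\subset\cU_\eps$ be a non-empty $C^\infty$ open set. Then there is $\cD\in\cV$ such that
$$
\{J^d_\gamma(\tilde\cD):\ \tilde\cD\in\cV\text{ is isospectral to }\cD\}
$$
contains a subset of positive Lebesgue measure of the manifold $\cB^d_\gamma(\cD)$.
\end{theorem}

So the obstructions of Section~1.2 are the only equations which the marked length spectrum of $\cD$ imposes on this jet. In particular, the problem has a negative answer.

\begin{corollary}\label{cor1}
A $C^\infty$ dense set of tables in $\cU_\eps$ admit a continuum of isospectral $C^\infty$ tables in which the orbits with code $123$ are pairwise non-congruent triangles.
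\end{corollary}

\begin{corollary}\label{cor2}
Given a periodic code and one of its vertices, a $C^\infty$ dense set of tables in $\cU_\eps$ admit isospectral $C^\infty$ tables whose curvatures at this vertex fill a set of positive measure.
\end{corollary}

\begin{proof}[Proof of the corollaries]
Take $d=2$. The length does not depend on the curvatures, and the derivative of $\mu_0$ with respect to each curvature is non-zero (Section~\ref{sec_res}). Hence, for $\gamma=123$, the manifold $\cB^2_\gamma$ submerses to the space of triangles of given perimeter, in which shapes form a two-parameter family. Every orbit has at least two vertices, so each curvature is also a submersion on $\cB^2_\gamma$. A submersion sends a compact set of positive measure to a set of positive measure.
\end{proof}

\subsection{Remarks}

\begin{enumerate}
\item Our setting resembles the way periods are read in~\cite{GRH}. Periodic sums see a weight only modulo coboundaries. What survives in the Taylor expansion at a saddle is the resonant part, whose quadratic coefficient is the weighted longitudinal cocycle of~\cite{GRH}, and homoclinic approximations extract it. Here, moving the mirrors produces a weight, and we show that its resonant part is all that prevents it from being made a coboundary.

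\item A coboundary is a function of two variables, while a mirror is a function of one. Two observations bridge the gap. First, on a small piece of $\Lambda$ any weight is cohomologous, up to order $k$, to a change of the mirrors at $k+1$ consecutive collisions. A Newton scheme then gives isospectral ``tables'' in which every point of $\Lambda$ has its own infinitesimal mirror. Second, these deformations themselves pull the collision points apart, so that for most parameters the infinitesimal mirrors fit into smooth convex curves.

\item Approximation of symplectic maps by compositions of maps given by functions of the position alone goes back at least to Turaev~\cite{Tu}; for reflections see Glutsyuk~\cite{Gl}. Our choice of parameters follows the proof that typical projections of a thin set have H\"older inverses~\cite{HK}. The iteration is of the kind introduced by Moser~\cite{Mos}.

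\item For period two, Corollary~\ref{cor2} is incompatible with the assertion in~\cite{BDKL} that the two curvatures are determined by the marked length spectrum. As we understand it, that assertion uses a dependence on the parity of $n$ of the leading coefficient in~\eqref{eq_hom} below. Formula~\eqref{eq_hom} has no such dependence. The recovery of Lyapunov exponents in~\cite{BDKL} is not affected.

\item The question for two {\it analytic} tables remains open, and we prove nothing about large obstacles. Corollary~\ref{cor2} does show that, without symmetry, analyticity would be needed already to recover the Taylor series at a periodic orbit.
\end{enumerate}

\section{Preliminaries}

\subsection{Coordinates}
We regard the support functions of the obstacles as one function $H(\theta)$ on a union of $m$ circles. The boundary point with outer normal $e(\theta)$ is $Z=He+H'e'$, and the radius of curvature is $R=H+H''$. An oriented line has coordinates $(\alpha,p)$, where $e(\alpha)$ is its direction and $p=\langle z,e'(\alpha)\rangle$ for $z$ on the line.

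A collision is a pair $x=(\theta,\phi)$ with $|\phi|<\pi/2$. Its outgoing and incoming lines $\pi_\pm(x)=(\alpha_\pm,p_\pm)$ are given by
$$
\alpha_+=\theta+\phi,\qquad\alpha_-=\theta-\phi+\pi,\qquad p_\pm=-H\sin\phi\pm H'\cos\phi .
$$
Near $\Lambda$ the maps $\pi_\pm$ are diffeomorphisms onto neighborhoods of $\Gamma=\pi_-(\Lambda)=\pi_+(\Lambda)$, and $T=\pi_-^{-1}\circ\pi_+$. We use the generating function of Bialy and Mironov~\cite{BM},
\begin{equation}\label{eq_S}
S=-2H\cos\phi,\qquad dS=p_-\,d\alpha_--p_+\,d\alpha_+ .
\end{equation}
Since $S=-\langle Z,e(\alpha_+)-e(\alpha_-)\rangle$, summation by parts shows that the sum of $S$ over a periodic orbit is its length. The invariant area form is $\pi_\pm^*(dp\wedge d\alpha)=R\cos\phi\,d\theta\wedge d\phi$.

Denote by $\iota$ both time reversals, $(\theta,\phi)\mapsto(\theta,-\phi)$ and $(\alpha,p)\mapsto(\alpha+\pi,-p)$. Then $\pi_+\circ\iota=\iota\circ\pi_-$. The words {\it even} and {\it odd} refer to $\iota$. A {\it pair} always means two collisions $x,x'$ with the same obstacle. For a pair we write $\Delta f=f(x)-f(x')$ and
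$$
\rho=|\Delta\theta|+|\Delta\cos\phi| .
$$
The distance from $x$ to $\{x',\iota x'\}$ is at most $C\rho^{1/2}$. If $f$ is even, then $|\partial_\phi f|\le\|f\|_{C^2}|\phi|$, and so
\begin{equation}\label{eq_even}
|\Delta f|\le C\|f\|_{C^2}\,\rho .
\end{equation}

\subsection{Small obstacles}\label{sec_small}
In this subsection the constants do not depend on $\eps$ or on $\cD\in\cU_\eps$. On $\Lambda$, the chord lengths and $\cos\phi$ are bounded above and below.

Fix a code. The reflection law says that $e(\theta_j)$ bisects the angle at $Z(\theta_j)$ formed with $Z(\theta_{j\pm1})$. This is a fixed point equation for the sequence $(\theta_j)$. It couples only nearest neighbors, and it has Lipschitz constant $C\eps$ in the supremum norm. By the implicit function theorem, replacing $H$ by $H+n$ replaces $\theta_j$ by
\begin{equation}\label{eq_shift}
\theta_j+w_j+O(\|n\|_{C^2}^2).
\end{equation}
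The {\it shift} $w$ solves the linearized equations
\begin{equation}\label{eq_lin}
\begin{gathered}
2w_j=\dot\alpha_{j-1}+\dot\alpha_j,\qquad y_j=R_jw_j+n_j',\\
-L_j\dot\alpha_j=y_j\cos\phi_j+y_{j+1}\cos\phi_{j+1}+n_{j+1}\sin\phi_{j+1}-n_j\sin\phi_j .
\end{gathered}
\end{equation}
Here $L_j$ and $\alpha_j$ are the length and direction of the chord leaving the $j$-th collision, $n_j=n(\theta_j)$ and $n_j'=n'(\theta_j)$. Since $R_j=O(\eps)$, the system has a unique bounded solution for any bounded data $(n_j,n'_j)$. This solution is Lipschitz in the data and in the coefficients.

\begin{lemma}\label{lem_small}
For small $\eps$ the following hold.
\begin{enumerate}
\item For $0<s<1$ there is a set of at most $Cs^{-1/20}$ codes which is an $s$-net in $\Lambda$ for all $\cD\in\cU_\eps$ at once. Consequently, the components of the $s$-neighborhood of $\Lambda$, or of a Lipschitz image of $\Lambda$, have diameter $O(s^{19/20})$.
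\item There is $c_0>0$ such that, for data with $|n_j|\le\eps$ and $0\le n_j'\le1$, we have $w_0\le-2c_0$ if $n_1'=1$, and $|w_0|\le c_0$ if $n'_{-1}=n'_0=n'_1=0$.
\item On $\Lambda$ write $d\theta=\xi+\eta$, where $\xi$ vanishes on the stable and $\eta$ on the unstable direction. Then $T^*\eta$ is a multiple of $\eta$ and $(T^{-1})^*\xi$ is a multiple of $\xi$, both by factors $O(\eps)$. There is an even continuous function $\sigma\in[C^{-1},C]$ such that the quadratic form $Q=\sigma\xi\eta$ is invariant under $T$ and $\iota$.
\end{enumerate}
\end{lemma}

\begin{proof}
If two codes agree on $[-k,k]$, then the collisions are $C(C\eps)^{k-1}$-close. There are at most $m^{2k+1}$ such words. This gives (1).

For (2), drop the terms $R_jw_j$ and $n_j$ in~\eqref{eq_lin}, which changes $w$ by $O(\eps)$. Then $-w_0$ is a combination of $n'_{-1},n'_0,n'_1$ with positive coefficients of order one.

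With zero data, \eqref{eq_lin} describes $DT$. It reads $w_j+A_j^-w_{j-1}+A_j^0w_j+A_j^+w_{j+1}=0$, with coefficients comparable to $\eps$. So the solutions which are bounded in the future, or in the past, decay by a factor $O(\eps)$ per step. Also $\dot\alpha_0=O(\eps)w_0$ on the former and $\dot\alpha_{-1}=O(\eps)w_0$ on the latter. Hence $\xi$ and $\eta$ are $O(\eps)$-close to $(d\theta+d\phi)/2$ and $(d\theta-d\phi)/2$. They are exchanged by $\iota$. Let $\sigma$ be the absolute value of the ratio of the area form to $\eps\,\xi\wedge\eta$.
\end{proof}

From now on $\eps$ is small and fixed, and constants may depend on it. The only exception is the symbol $O(\eps)$.

\subsection{Resonant terms and homoclinic approximations}\label{sec_res}
Adding $tn$ to $H$ adds the weight $-2tn(\theta)\cos\phi$ to $S$. The $d$-jets of $n$ at the vertices of $\gamma$, chosen independently at different vertices, define a tangent vector to $\cJ^d_\gamma$. If this vector is zero, then the vertices do not move. Hence $w=n=n'=0$ there, and the higher derivatives vanish because $\dot R=n+n''$. By counting dimensions we can therefore identify the tangent space of $\cJ^d_\gamma$ with the space of such $d$-jets.

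Take $n=(\theta-\theta_j)^{2l}$ near one vertex, with $l\ge1$. This does not change $\ell,\mu_0,\dots,\mu_{l-2}$. To first order it composes the reflection with the Hamiltonian flow of the weight. So the derivative of $\mu_{l-1}$ is a non-zero multiple of the coefficient of $Q^l$ in $2\cos\phi\,(\xi+\eta)^{2l}$, summed over the visits to this vertex. That coefficient is positive. Since a dilation changes $\ell$, the differentials of $\ell,\mu_0,\dots,\mu_{\lfloor d/2\rfloor-1}$ are independent.

For orientation we recall why $\mu_0$ is a spectral invariant; this is not used in the proofs. In Birkhoff coordinates, with the primitive $(x\,dy-y\,dx)/2$, one turn along $\gamma$ has action $\ell+O((xy)^2)$. Let a homoclinic orbit leave at $(0,y_{\rm out})$ and come back at $(X,Y)=(x_{\rm in},0)$. The action of the excursion has differential $\pm(x_{\rm in}\,dY+y_{\rm out}\,dx)/2$ there. The periodic orbit with one excursion and $n$ turns has $Y\sim\mu_0^ny_{\rm out}$ and $x\sim\mu_0^nx_{\rm in}$. Its length is therefore
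\begin{equation}\label{eq_hom}
n\ell+\ell'\pm x_{\rm in}y_{\rm out}\,\mu_0^n+o(\mu_0^n),
\end{equation}
where $\ell'$ and the sign do not depend on $n$.

\subsection{Deformations in the space of lines}
Let $\Lambda_s$ and $\Gamma_s$ be the complex $s$-neighborhoods of $\Lambda$ and $\Gamma$. Call $\cD\in\cU_\eps$ {\it $\delta$-analytic} if $H$ coincides near $\Lambda$ with an even holomorphic function $\hat H$ on $\Lambda_\delta$ which is real at real points and satisfies $\partial_\phi\hat H=0$. We also require that $\|\hat H\|_{C^3}$ exceeds the bound for $\|H\|_{C^3}$ on $\cU_\eps$ by at most $1$. Note that $\hat H$ is a function of $\theta$ only locally. Using $\hat H$ we extend $S$, $\pi_\pm$ and $T^{\pm1}$ holomorphically to $\Lambda_{c\delta}$, and $\pi_\pm^{-1}$ to $\Gamma_{c\delta}$, with uniformly bounded first derivatives. We fix $c>0$ so that also $\pi_\pm(\Lambda_{cs})\subset\Gamma_{s/2}$ for $s\le\delta$.

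A {\it deformation of radius $s\le\delta$} consists of a holomorphic map $h$ of $\Gamma_s$ into the complexified space of lines and an odd holomorphic function $g$ on $\Gamma_s$, such that
$$
h\circ\iota=\iota\circ h,\qquad h^*(p\,d\alpha)=p\,d\alpha+dg .
$$
We require its {\it size} $\|h-id\|_{C^1}+\|g\|_{C^1}$ to be at most a small fixed $\kappa$. On $\Lambda_{cs}$ put
$$
(\tilde\alpha_\pm,\tilde p_\pm)=h\circ\pi_\pm,\qquad\tilde S=S+g\circ\pi_--g\circ\pi_+ .
$$
Then $\tilde S$ has the same periodic sums as $S$, and
\begin{equation}\label{eq_St}
d\tilde S=\tilde p_-\,d\tilde\alpha_--\tilde p_+\,d\tilde\alpha_+ .
\end{equation}
Define local coordinates $\Phi=(\tilde\theta,\tilde\phi)$, close to $(\theta,\phi)$, by $\tilde\alpha_+=\tilde\theta+\tilde\phi$ and $\tilde\alpha_-=\tilde\theta-\tilde\phi+\pi$. Put $\tilde H=-\tilde S/(2\cos\tilde\phi)$. By~\eqref{eq_S}, the deformed lines obey a law of reflection when $\tilde H$ depends only on $\tilde\theta$. So we define the {\it defect}
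\begin{equation}\label{eq_E}
E=\partial_{\tilde\phi}\tilde H=\frac{\tilde p_++\tilde p_-}{2\cos\tilde\phi}+\tilde H\tan\tilde\phi .
\end{equation}
The functions $\tilde\theta,\tilde H$ are even and $\tilde\phi,E$ are odd.

For an odd function $v$ of lines let $f_t$ be the flow of $X_v=v_p\partial_\alpha-v_\alpha\partial_p$. {\it Flowing $(h,g)$ by $v$} gives the deformations
$$
h_t=h\circ f_t,\qquad g_t=g\circ f_t+\int_0^t(pv_p-v)\circ f_{t'}\,dt' .
$$
At $t=0$ we have $\dot g=(h^*(p\,d\alpha))(X_v)-v$. Let $Y$ be the vector field on collisions with $Y\tilde\alpha_\pm=\partial_t\tilde\alpha_\pm$, so that $|Y|\le C\sup|X_v|$. By~\eqref{eq_St}, $\partial_t\tilde S=Y\tilde S+v\circ\pi_+-v\circ\pi_-$. Hence the $t$-derivative of $\tilde H$ at fixed $(\tilde\theta,\tilde\phi)$, and the $t$-derivative of $E$ at a fixed collision, are
\begin{equation}\label{eq_N}
N_v=\frac{v\circ\pi_--v\circ\pi_+}{2\cos\tilde\phi}\qquad\text{and}\qquad \dot E=\partial_{\tilde\phi}N_v+YE .
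\end{equation}

At the trivial deformation these formulas make sense for smooth $v$. An {\it infinitesimal solution} is a smooth real odd function $v$ such that $\partial_\phi N_v$ vanishes to infinite order on $\Lambda$. Then the Taylor series of $N_v$ at a point of $\Lambda$ involves only $\theta$. In particular $v$ defines a tangent vector to $\cJ^d_\gamma$. This vector is tangent to $\cB^d_\gamma$, because the flow of $v$ is a symplectic change of coordinates which preserves periodic sums. The velocity of $\tilde\theta$ is the even function
$$
w_v=\tfrac12(v_p\circ\pi_++v_p\circ\pi_-).
$$
Along trapped orbits it solves the linearized reflection law~\eqref{eq_lin} with data $(N_v,\partial_\theta N_v)$. We cut off $N_v$, $w_v$ and the velocity of $\tilde\phi$ outside a fixed neighborhood of $\Lambda$, preserving parity.

\subsection{Whitney extension theorem}\label{sec_W}
Let $n_0,n_1,\dots$ be functions on a compact subset $X$ of a circle. Suppose that for every $s$ there is $W_s>0$ such that, for $l\le s$ and $\theta,\theta'\in X$,
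$$
|n_l|\le W_s,\qquad\Big|n_l(\theta')-\sum_{j=0}^{s-l}n_{l+j}(\theta)\frac{(\theta'-\theta)^j}{j!}\Big|\le W_s|\theta'-\theta|^{s+1-l}.
$$
Then, given $r$, there is $n\in C^\infty$ with $n^{(l)}=n_l$ on $X$ for all $l$ and $\|n\|_{C^r}\le C_rW_r$, where $C_r$ does not depend on $X$. Indeed, Whitney's theorem~\cite[Chapter~I]{Mal} gives a $C^\infty$ extension, and also a $C^r$ extension with this bound. Their difference is $r$-flat on $X$, so it is a $C^r$ limit of smooth functions vanishing near $X$.

\section{Proof of Theorem~\ref{thm_main}}

We deduce Theorem~\ref{thm_main} from two results, which are proved in Sections~\ref{sec4} and~\ref{sec5}. The first removes a small defect.

\begin{theorem}\label{thm_newton}
Let $K\ge30$ be an integer and let $\delta$ be sufficiently small, depending on $K$. Let $(h_0,g_0)$ be a deformation of a $\delta$-analytic table, of radius $\delta$ and size at most $\kappa/2$, with $|E_0|\le\delta^K$. Then there are deformations $(h_\nu,g_\nu)$ of radii $\delta_\nu=\delta^{(3/2)^\nu}$ such that
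$$
|E_\nu|\le\delta_\nu^{K+\nu},\qquad |h_{\nu+1}-h_\nu|+|g_{\nu+1}-g_\nu|\le\delta_\nu^{K+\nu-4}.
$$
The construction preserves reality and holomorphic dependence on parameters.
\end{theorem}

The second provides directions in which to deform.

\begin{theorem}\label{thm_inf}
Let $\cD^0\in\cU_\eps$ have analytic boundary. There are infinitesimal solutions $v_1,\dots,v_M$ and $c_1>0$ such that
\begin{enumerate}
\item $|\Delta\theta|+\max_i|\Delta w_{v_i}|\ge c_1\rho$ for all pairs in a neighborhood of $\Lambda$;
\item the tangent vectors defined by the $v_i$ span the tangent space of $\cB^d_\gamma(\cD^0)$.
\end{enumerate}
\end{theorem}

Choose an analytic table $\cD^0$ and $r\ge\max(3,d)$ such that $\cV$ contains a $C^r$ neighborhood of $\cD^0$. Fix $v_1,\dots,v_M$ as in Theorem~\ref{thm_inf}. We let $\delta\to0$ and put
$$
b=\delta^{1/3},\qquad a_1=\delta^{1000r},\qquad a_2=a_1^{20r},\qquad\tau=a_2^{3r}.
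$$
Two preliminary perturbations $\cD^1$, $\cD^2$ will give a $\delta$-analytic table in which collisions are separated on the boundary down to a scale much finer than $\delta$. We will then deform $\cD=\cD^2$ isospectrally. Superscripts indicate the table, and trapped sets are identified through codes. Until Step~4, $\rho$ is measured in $\cD^0$.

\begin{lemma}\label{lem_sep}
Let $a$ be small and $s\ge a^{1/10}$. On a table close to $\cD^0$ consider functions $n_i$ with $\sum_i\|n_i\|_{C^r}\le a^{-1/10}$ and shifts $w_i$. Suppose that
$$
|\Delta\theta|+\max_i|\Delta w_i|\ge a^{1/10}
$$
for all trapped pairs with $\rho\ge s/2$. Then there are $t_i\in[-a,a]$ such that, in the table $H+\sum t_in_i$, all trapped pairs with $\rho\ge s$ have $|\Delta\theta|\ge a^{3/2}$.
\end{lemma}

\begin{proof}
Choose the $t_i$ independently and uniformly. By~\eqref{eq_shift} the new normal angle is $\theta+\sum t_iw_i+O(a^{9/5})$, and $\sum t_iw_i=O(a^{9/10})$. Take an $a^2$-net from Lemma~\ref{lem_small}(1). It has $O(a^{-1/5})$ pairs. Consider one with $\rho\ge s/2$ and the event $|\Delta\theta+\sum t_i\Delta w_i|\le2a^{3/2}$. If $|\Delta\theta|\ge a^{1/10}/2$, this event is empty. Otherwise some $|\Delta w_i|\ge a^{1/10}/2$, and its probability is $O(a^{2/5})$. So some choice of the $t_i$ avoids all these events. Passing from the net to arbitrary pairs costs $O(a^2)$.
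\end{proof}

\subsection*{Step 1: separation at scale $b$}
Let $I$ run over the components of the $b^2$-neighborhood of $\theta(\Lambda^0)$. They have length $O(b^{1.9})$. Pick $\theta_I\in I$. Let $n_I$ be supported in $I$ and equal to $\theta-\theta_I$ on the $b^2/2$-neighborhood of $I\cap\theta(\Lambda^0)$. Standard cutoffs give $\sum\|n_I\|_{C^r}\le b^{-2r-1}\le a_1^{-1/10}$.

Consider a trapped pair with $\rho\ge b/2$ and $|\Delta\theta|\le b^2$. Let $I$ contain $\theta(Tx)$. It does not contain $\theta(x')$, which belongs to another obstacle. It contains neither $\theta(Tx')$ nor $\theta(T^{-1}x')$. Indeed, otherwise two chords would have $O(b^{1.9})$-close endpoints, which gives $\phi(x)=\pm\phi(x')+O(b^{1.9})$ and contradicts $\rho\ge b/2$. By Lemma~\ref{lem_small}(2), $|\Delta w_I|\ge c_0$.

So Lemma~\ref{lem_sep} applies with $a=a_1$ and $s=b$. We obtain a table $\cD^1$, which is $a_1^{9/10}$-close to $\cD^0$ in $C^r$, such that
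\begin{equation}\label{eq_sep1}
\rho\ge b\quad\Longrightarrow\quad|\Delta\theta^1|\ge a_1^{3/2}.
\end{equation}

\subsection*{Step 2: separation at scale $a_1^{1/2}$}
Divide $\Lambda^0$ into {\it clusters}, the classes of the equivalence relation generated by $\rho<b$. Pick a point $x_\cC$ in each cluster $\cC$. By Lemma~\ref{lem_small}(1), every point of $\cC$ is within $b^{1/3}$ of $x_\cC$ or of $\iota x_\cC$.

The Taylor polynomial $P_{i,\cC}$ of $N_{v_i}$ of degree $k$ at $x_\cC$ depends only on $\theta$, and it is also the Taylor polynomial at $\iota x_\cC$. Fix $k$, independent of $\delta$, so large that on $\cC$
$$
|P_{i,\cC}-N_{v_i}|+|P_{i,\cC}'-\partial_\theta N_{v_i}|\le a_1 .
$$
By~\eqref{eq_sep1} there is a smooth function $n_i(\theta)$ which equals $P_{i,\cC}$ on the $a_1^{3/2}/4$-neighborhood of $\theta^1(\cC)$ for every $\cC$, with $\|n_i\|_{C^r}=O(a_1^{-3r/2})=o(a_2^{-1/10})$.

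Compare system~\eqref{eq_lin} for $(\cD^1,n_i)$ with the one for $(\cD^0,N_{v_i})$. Data and coefficients differ by $O(a_1^{9/10})$. So the shift of $n_i$ is $w_{v_i}+O(a_1^{9/10})$. By Theorem~\ref{thm_inf}(1), Lemma~\ref{lem_sep} applies to $\cD^1$ with $a=a_2$ and $s=a_1^{1/2}$. We obtain a table $\cD=\cD^2\in\cV$ such that
\begin{equation}\label{eq_sep2}
\rho\ge a_1^{1/2}\quad\Longrightarrow\quad|\Delta\theta^2|\ge a_2^{3/2}.
\end{equation}

This table is $\delta$-analytic. On the complex $3\delta$-ball around a point $x\in\cC$ with $\theta^0(x)\in I$ put
$$
\hat H=H^0+t_I(\theta-\theta_I)+\sum_it_iP_{i,\cC},
$$
where $t_I$ and $t_i$ are the parameters chosen in Steps~1 and~2. Overlapping balls have the same $I$ and $\cC$, so $\hat H$ is well defined. It agrees with $H^2$ on the real $a_1^2$-neighborhood of $\Lambda^2$. Every derivative of $\hat H-H^0$ is $O(a_1)$.

\subsection*{Step 3: a family with vanishing defect}
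On each component of $\Gamma^0_{3\delta}$ replace $v_i$ by its Taylor polynomial of degree $k$ at a point of $\Gamma^0$, and let $\hat v_i$ be the odd part of the result. The components have diameter $O(\delta^{19/20})$. So, for large fixed $k$, the function $\hat v_i$ is $O(a_1)$-close in $C^{r+2}$ to $v_i$ at real points. On the complex $3\delta$-ball around any point of $\Gamma^0$ it is equally close to the Taylor polynomial of $v_i$ at that point. Since $v_i$ is an infinitesimal solution for $\cD^0$ and $\hat H-H^0=O(a_1)$, we get $\partial_\phi N_{\hat v_i}=O(a_1)$ on $\Lambda^2_{c\delta}$ for the table $\cD^2$.

Now let $t\in\mathbb C^M$, $|t_i|\le2\tau$, be a new parameter. Flow the trivial deformation of $\cD^2$ by $\sum t_i\hat v_i$ for time one. By~\eqref{eq_N} the defect of the result is $O(\tau a_1+\tau^2)$. It is therefore at most
$$
\tau a_1^{1/2}=\delta^K,\qquad K=60000r^3+500r .
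$$
Apply Theorem~\ref{thm_newton}. Let $f_\nu$ be any one of the three functions
$$
\tilde\theta_\nu-\theta,\qquad\tilde\phi_\nu-\phi,\qquad D_\nu=\tilde H_\nu-\hat H\circ\Phi_\nu .
$$
Let $f^{\rm lin}$ be the corresponding first order term computed from $\sum t_iv_i$ and $\cD^0$. It equals $\sum t_iw_{v_i}$ in the first case and $\sum t_iN_{v_i}$ in the third. Take even cutoffs $\chi_\nu$, equal to $1$ near $\Lambda^2$ and supported in its real $c\delta_\nu/2$-neighborhood, with $\|\chi_\nu\|_{C^l}\le C_l\delta_\nu^{-l}$. Put
$$
f=f^{\rm lin}+\chi_0(f_0-f^{\rm lin})+\sum_{\nu\ge0}\chi_{\nu+1}(f_{\nu+1}-f_\nu).
$$
By the Cauchy estimates, the $\nu$-th term of the series has $C^l$ norm at most $C_l\delta_\nu^{K+\nu-4-3l/2}$. So $f$ is $C^\infty$, and its jets on $\Lambda^2$ are the limits of the jets of $f_\nu$. The term with $\chi_0$ is $O(\tau a_1\delta^{-r-1})$ in $C^{r+1}$ and $O(\tau\delta^{-K/2})$ in $C^{K/2}$. Altogether,
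\begin{equation}\label{eq_bounds}
\|f-f^{\rm lin}\|_{C^{r+1}}=o(\tau),\qquad\|f\|_{C^{K/2}}=o(1).
\end{equation}
From now on $t$ is real and lies in $[-\tau,\tau]^M$. The Cauchy estimate in $t$ gives
\begin{equation}\label{eq_dt}
\|\partial_{t_i}(f-f^{\rm lin})\|_{C^{r+1}}=o(1).
\end{equation}

We have constructed a smooth diffeomorphism $\Phi=(\tilde\theta,\tilde\phi)$ commuting with $\iota$, and a smooth even function $D$. Put $G=D\circ\Phi^{-1}$. Then
$$
\|G\|_{C^{r+1}}=O(\tau),\qquad\|G\|_{C^{K/2}}=o(1).
$$
Since $\partial_{\tilde\phi_\nu}D_\nu=E_\nu$, the function $\partial_\phi G$ vanishes to infinite order on $\Phi(\Lambda^2)$.

\subsection*{Step 4: choice of parameters}
We now measure $\rho$ in $\cD^2$, which changes it by $O(a_1^{9/10})$. We claim that, for a set of $t$ of relative measure $1-o(1)$, all pairs in $\Lambda^2$ satisfy
\begin{equation}\label{eq_sep3}
|\Delta\tilde\theta|\ge(\tau\rho)^2 .
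\end{equation}

Fix a pair. By~\eqref{eq_even}, \eqref{eq_bounds} and~\eqref{eq_dt},
$$
\Delta\tilde\theta=\Delta\theta+O(\tau\rho),\qquad\partial_{t_i}\Delta\tilde\theta=\Delta w_{v_i}+o(\rho).
$$
By Theorem~\ref{thm_inf}(1), either $|\Delta\tilde\theta|\ge c_1\rho/4$ for all $t$, or there is $i$ such that $|\partial_{t_i}\Delta\tilde\theta|\ge c_1\rho/4$ for all $t$.

For each dyadic number $s\le8$ take a $(\tau s)^2$-net in $\Lambda^2$. For every pair in this net with $\rho\in[s/2,4s]$, discard those $t$ for which $|\Delta\tilde\theta|<10(\tau s)^2$. There are $O((\tau s)^{-1/5})$ pairs, and each removes relative measure $O(\tau s)$. The sum over $s$ is $O(\tau^{4/5})$. Since $\tilde\theta$ is $2$-Lipschitz, for the remaining $t$ every pair with $\rho\in[s,2s]$ has $|\Delta\tilde\theta|\ge6(\tau s)^2$. This proves the claim.

\subsection*{Step 5: assembling the mirrors}
Fix $t$ satisfying~\eqref{eq_sep3}. Two points of $\Phi(\Lambda^2)$ with the same normal angle then differ at most by $\iota$. Hence $n_l=\partial_\theta^lG$ are well defined functions on $X=\tilde\theta(\Lambda^2)$.

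Let $(\theta,\phi)$ and $(\theta',\phi')$ be the images under $\Phi$ of a pair. By evenness we may assume $\phi,\phi'\ge0$, so that $|\phi-\phi'|\le C\rho^{1/2}$. Go from $(\theta',\phi')$ to $(\theta',\phi)$ using the flatness of $\partial_\phi G$, and then to $(\theta,\phi)$ using Taylor's formula. For every $k\ge1$ this bounds the remainder in Section~\ref{sec_W} by
\begin{equation}\label{eq_rem}
\|G\|_{C^{s+1}}|\theta'-\theta|^{s+1-l}+C_k\|G\|_{C^{s+k}}\,\rho^{k/2}.
\end{equation}
Taking $k=4(s+1)$ and using~\eqref{eq_sep3}, we see that every $W_s$ is finite.

For $s=r$ we show that the second term of~\eqref{eq_rem} is $o(1)|\theta'-\theta|^{r+1}$.
\begin{itemize}
\item If $\rho\ge2a_1^{1/2}$, then $|\theta'-\theta|\ge a_2^{3/2}/2$ by~\eqref{eq_sep2}. Take $k=1$ and use $\tau=o(a_2^{3(r+1)/2})$.
\item If $\rho\le2a_1^{1/2}=2\delta^{500r}$, then $\tau\ge\delta^K\ge(\rho/2)^{K/(500r)}$. So~\eqref{eq_sep3} gives $|\theta'-\theta|^{r+1}\ge C^{-1}\rho^{K/100}$. Take $k=K/4$, which makes the second term $O(\rho^{K/8})$.
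\end{itemize}
Thus $W_r=o(1)$. By Section~\ref{sec_W} there is a $C^\infty$ function $n$ with these jets on $X$ and $\|n\|_{C^r}=o(1)$. Therefore $H^2+n$ is the support function of a table $\cD_t\in\cV$.

On $\Lambda^2$ the jets of $(H^2+n)\circ\tilde\theta$ are those of $\hat H\circ\Phi+D$, which are the limits of the jets of $\tilde H_\nu$. Compare~\eqref{eq_S} for $\cD_t$ with the limit of~\eqref{eq_St}. We find that, for $x\in\Lambda^2$, the collision $\Phi(x)$ of $\cD_t$ has outgoing and incoming lines $\lim h_\nu(\pi_\pm x)$. Since $\pi_+x=\pi_-Tx$, the map $\Phi$ sends trapped orbits of $\cD$ to orbits of $\cD_t$ with the same codes. The image of a periodic orbit has length $\lim\sum\tilde S_\nu=\sum S$. So $\cD_t$ is isospectral to $\cD$.

\subsection*{Step 6: the jets along $\gamma$}
For every $t\in[-\tau,\tau]^M$, discarded or not, the Taylor series of $\hat H+G$ along the image under $\Phi$ of the orbit $\gamma$ define a point $J(t)\in\cJ^d_\gamma$. It lies in $\cB^d_\gamma(\cD)$, because the periodic sum is unchanged and the limit of the jets of $h_\nu$ is a formal symplectic conjugacy. By~\eqref{eq_dt}, $\partial_{t_i}J$ is $o(1)$-close to the tangent vector defined by $v_i$. By Theorem~\ref{thm_inf}(2), $J$ is a submersion to $\cB^d_\gamma(\cD)$ for small $\delta$. The parameters which were not discarded form a compact set of positive measure, and for them $J(t)=J^d_\gamma(\cD_t)$. This proves Theorem~\ref{thm_main}.\qed

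\section{Proof of Theorem~\ref{thm_newton}}\label{sec4}

We first solve the linearized equation approximately. The point is that a weight on a small piece of $\Lambda$ can be shared among the next $k+1$ mirrors.

\begin{lemma}\label{lem_lin}
There is $C_0$ with the following property. Let $k\ge1$ and $\delta\le e^{-C_0k^3}$. Consider a deformation of radius $\delta$ of a $\delta$-analytic table, and any odd holomorphic function $E$ on $\Lambda_{c\delta}$. Then there is a holomorphic odd function $v$ on $\Gamma_{\delta^{1.45}}$, linear in $E$, such that
$$
|v|\le\delta^{-1}\sup|E|,\qquad|E+\partial_{\tilde\phi}N_v|\le\delta^{k/4-2}\sup|E|\quad\text{on }\Lambda_{c\delta^{1.45}}.
$$
\end{lemma}

\begin{proof}
Assume $\sup|E|=1$. Let $\cC$ be a component of $\Lambda_{\delta^{1.4}}$ and pick $x_\cC\in\cC\cap\Lambda$. Let $A$ be a large constant which bounds the derivatives of $T^{\pm1}$, and put $\delta_*=cA^{-k-1}\delta$. On the ball of radius $\delta_*$ around $x_\cC$ the maps $T^j$, $0\le j\le k$, are defined and take values in $\Lambda_{c\delta}$. We use the coordinate $z=(x-x_\cC)/\delta_*$ on this ball. By Lemma~\ref{lem_small}(1), $\cC$ has diameter $O(\delta^{1.33})$. So $|z|\le\delta^{1/4}$ on $\cC$.

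Integrating at fixed $\tilde\theta$, define the weight
$$
F=2\cos\tilde\phi\int_{\tilde\phi(x_\cC)}^{\tilde\phi}E ,
$$
which is bounded on $|z|<1$. Put $\zeta_j=(\tilde\theta\circ T^j-\tilde\theta(T^jx_\cC))/\delta_*$, so that $|\zeta_j|\le2A^k$. We claim that there are numbers $\beta_{jl}$ with $|\beta_{jl}|\le e^{Ck^3}$ such that
\begin{equation}\label{eq_ridge}
F=\sum_{j=0}^kF_j+O(|z|^{k+1}),\qquad F_j=(2\cos\tilde\phi\circ T^j)\sum_{l=j}^k\beta_{jl}\zeta_j^l .
\end{equation}

Let $\lambda_j$ be the linear part of $\zeta_j$ in $z$. The form $d\tilde\theta$ is close to $\xi+\eta$. So Lemma~\ref{lem_small}(3) and preservation of area give $|\lambda_i\wedge\lambda_j|\ge C^{-1}$ for $i\ne j$. Consequently $\lambda_0^l,\dots,\lambda_l^l$ form a basis of the homogeneous polynomials of degree $l$. The coefficient of $\lambda_j^l$ in a polynomial is found by differentiating once along each $\ker\lambda_i$, $i\neq j$. Hence it is at most $e^{Ck^2}$ times the norm of the polynomial. Now determine the $\beta_{jl}$ successively for $l=0,\dots,k$, each time cancelling the terms of degree $l$ of the remainder. Each step multiplies the bound for the remainder on $|z|<1$ by at most $e^{Ck^2}$. This proves the claim.

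By the Schwarz lemma, the remainder in~\eqref{eq_ridge} and its first derivatives in $x$ are at most $e^{Ck^3}\delta_*^{-1}\delta^{k/4}$ on $\cC$.

Doing this for all $\cC$ defines functions $F_j$ on $\Lambda_{\delta^{1.4}}$. On $\Lambda_{\delta^{1.42}}$ put
$$
u=\sum_{j=1}^k\sum_{i=1}^jF_j\circ T^{-i},\qquad\text{so that}\qquad u\circ T-u=\sum_{j=0}^k(F_j-F_j\circ T^{-j}),
$$
and let $v=u\circ\pi_-^{-1}$. Locally, $F_j\circ T^{-j}$ is $2\cos\tilde\phi$ times a polynomial in $\tilde\theta$. Therefore
$$
\partial_{\tilde\phi}N_v=-\partial_{\tilde\phi}\frac{\sum_jF_j}{2\cos\tilde\phi}=-E+O(e^{Ck^3}\delta_*^{-1}\delta^{k/4}).
$$
Both estimates follow if $C_0$ is large. Since $E$ is odd, $-v\circ\iota$ satisfies them too, and we replace $v$ by its odd part.
\end{proof}

\begin{remark}\label{rem_jets}
Fix an analytic table, the trivial deformation, a function $E$ holomorphic near $\Lambda$, and integers $1\le l\le k$. Let $j^l$ denote the $l$-jet. As $\delta\to0$,
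$$
\sup_\Gamma|j^lv|\le C_k\sup_\Lambda|j^{l-1}E|+o(1).
$$
Indeed, the unscaled coefficient $\beta_{ji}\delta_*^{-i}$ is a linear function of the $i$-jet of $F$ at $x_\cC$, of norm at most $C_k$. This bounds the contribution of the terms with $i\le l$. The terms with $i>l$ contribute $O(\operatorname{diam}\cC)$.
\end{remark}

We now prove Theorem~\ref{thm_newton}. For small $\delta$ we have $\delta_\nu\le e^{-C_0(4(K+\nu))^3}$ for all $\nu$. So it suffices to describe the passage from $(\delta,K)$ to $(\delta^{3/2},K+1)$.

Apply Lemma~\ref{lem_lin} to the defect $E$, with $k=4K$. Then $|v|\le\delta^{K-1}$, and $|X_v|\le\delta^{K-3}$ on $\Gamma_{\delta^{1.45}/2}$. Flow the deformation by $v$. For complex times $|t|\le\delta^{5-K}$ the flow moves points of $\Gamma_{2\delta^{3/2}}$ by at most $\delta^2$. By the explicit formula~\eqref{eq_E}, the defect $E(t)$ is holomorphic and bounded for these $t$ on $\Lambda_{c\delta^{3/2}}$. The Cauchy estimates and~\eqref{eq_N} give
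\begin{align*}
|E(1)|&\le|E+\partial_{\tilde\phi}N_v|+|YE|+C\delta^{2K-10}\\
&\le\delta^{2K-2}+C\delta^{2K-4}+C\delta^{2K-10}\le(\delta^{3/2})^{K+1}.
\end{align*}
The deformation changes by $O(\delta^{K-3})$ on $\Gamma_{2\delta^{3/2}}$. Hence its size on $\Gamma_{\delta^{3/2}}$ changes by at most $\delta^{K-5}$, and the sizes stay below $\kappa$ throughout the iteration.

The components $\cC$ and the points $x_\cC$ do not depend on the deformation. All other operations are holomorphic and commute with complex conjugation.\qed

\section{Proof of Theorem~\ref{thm_inf}}\label{sec5}

In this section the table is $\cD^0$ and the deformation is trivial. A {\it formal solution of order $l$} is a continuous field $U$ of $l$-jets of real functions over $\Gamma$ such that, at each $x\in\Lambda$, the $l$-jet $N_U$ has the form $\sum_{i\le l}n_i(x)(\theta-\theta(x))^i$. We require no compatibility between the jets at nearby points. The odd part of a formal solution is again a formal solution.

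\begin{lemma}\label{lem_approx}
Every odd formal solution of order $l\ge1$ is a uniform limit on $\Gamma$ of $l$-jets of infinitesimal solutions.
\end{lemma}

\begin{proof}
Put $K=2l+30$ and $k=8K$. Since $\Gamma$ is totally disconnected, there is an odd, locally polynomial function $v_0$ whose $l$-jet is as close to $U$ as we like. Then $E=\partial_\phi N_{v_0}$ is holomorphic near $\Lambda$, and its $(l-1)$-jet on $\Lambda$ is correspondingly small.

Apply Lemma~\ref{lem_lin} with this $k$ and with $\delta\to0$. By Remark~\ref{rem_jets} the correction has a small $l$-jet on $\Gamma$. The new error is $O(\delta^{2K-2})$, which is less than $\delta_1^{K+1}$, where $\delta_\nu=\delta^{(3/2)^\nu}$ as before. Continue to apply Lemma~\ref{lem_lin} to the error at the radii $\delta_\nu$, $\nu\ge1$, with $k=4(K+\nu)$. The errors are at most $\delta_\nu^{K+\nu}$ and the corrections are at most $\delta_\nu^{K+\nu-1}$.

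Add $v_0$ and all the corrections, with even cutoffs as in Step~3. The sum is an infinitesimal solution. The corrections with $\nu\ge1$ contribute $o(1)$ to its $C^l$ norm.
\end{proof}

Formal solutions are governed by resonant terms. Put $u=U\circ\pi_-$, and let $u_i$ be its homogeneous part of degree $i$. The equations are
\begin{equation}\label{eq_coh}
u_i-T^*u_i=2n_i\cos\phi\,(\xi+\eta)^i+\Theta_i,\qquad0\le i\le l,
\end{equation}
where $\Theta_i$ is linear in the data of lower degree. Expand in the monomials $\xi^j\eta^{i-j}$ and use Lemma~\ref{lem_small}(3).
\begin{itemize}
\item A component $P$ of the right-hand side with $j<i-j$ determines the component $\sum_{\nu\ge0}(T^\nu)^*P$ of $u_i$. One with $j>i-j$ determines the component $-\sum_{\nu\ge1}(T^{-\nu})^*P$. These are the unique bounded solutions.
\item If $i$ is even, write the resonant component of $u_i$ as $\beta Q^{i/2}$. The equation says that $\beta-\beta\circ T$ is a positive multiple of $n_i$ plus a known term.
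\end{itemize}
So we may prescribe any continuous $n_i$ for odd $i$ and any continuous $\beta$ for even $i$, and these determine the formal solution. The same is true over any closed invariant subset of $\Lambda$. Consequently, a formal solution over such a subset extends to $\Lambda$.

\subsection*{Proof of (2)}
Prescribe $d$-jets of $n$ at the vertices of $\gamma$. Equations~\eqref{eq_coh} can be solved along $\gamma$ provided that, for each even $i\le d$, the resonant coefficients of the right-hand side sum to zero. (We normalize $\beta$ to vanish at one point, so that these conditions are linear in $n$.) This defines a subspace of codimension at most $1+\lfloor d/2\rfloor$.

For $n$ in this subspace, time reversal gives an odd formal solution over $\gamma\cup\iota\gamma$. Extend it to $\Lambda$ and take the odd part. Applying Lemma~\ref{lem_approx} to a basis, we obtain infinitesimal solutions whose tangent vectors span a subspace of codimension at most $1+\lfloor d/2\rfloor$. They are tangent to $\cB^d_\gamma(\cD^0)$, which has exactly this codimension. This proves~(2).

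\subsection*{Proof of (1)}
An even smooth function is a smooth function of $(\theta,\cos\phi)$. By compactness it suffices to prove two statements.
\begin{enumerate}
\item[(a)] For every trapped pair with $\Delta\theta=0$ and $\rho>0$, some infinitesimal solution has $\Delta w_v\ne0$.
\item[(b)] For every $x\in\Lambda$, some infinitesimal solution has $\partial w_v/\partial(\cos\phi)\ne0$ at $x$.
\end{enumerate}
The condition in (b) means $\partial_\phi w_v\ne0$ if $\phi(x)\ne0$, and $\partial^2_\phi w_v\ne0$ if $\phi(x)=0$. All these are open conditions on a finite jet of $v$. By Lemma~\ref{lem_approx} it is enough to satisfy them with odd formal solutions.

In case (a), the angle $\theta(Tx)$ differs from $\theta(x')$ and from $\theta(T^{\pm1}x')$, as in Step~1. Take $l=1$ and $u_0=n_0=0$. Let $n_1$ be a continuous function of $\theta$ with values in $[0,1]$, equal to $1$ at the first of these angles and to $0$ at the other three. The resulting formal solution is odd by uniqueness, and its $w$ solves~\eqref{eq_lin}. Lemma~\ref{lem_small}(2) gives $\Delta w\ne0$.

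For (b) we use formal solutions which are homogeneous of degree $l=2$ or $3$. Let $X_\pm$ be the Hamiltonian vector fields of the jets $U\circ\pi_\pm$ at $x$, so that $2w=X_+\alpha_++X_-\alpha_-$. The two Hamiltonians differ by a multiple of $(\theta-\theta(x))^l$. So, to order $l-1$ on the line $\theta=\theta(x)$, we have $X_+=X_-$ and $w=X_-\theta$. The latter is a non-vanishing multiple of $\partial_\phi u$. Let $V$ be the vector with $\xi(V)=1$ and $\eta(V)=-1$, which is tangent to this line. We conclude that $\partial_\phi^{l-1}w(x)\ne0$ if and only if $u_l(V)\ne0$.

If $\phi(x)=0$, take $l=3$ and $2n_3\cos\phi=1$. The solution of~\eqref{eq_coh} is odd by uniqueness, and
$$
u_3=3\xi\eta^2+\eta^3+O(\eps),\qquad u_3(V)=2+O(\eps)\ne0 .
$$

If $\phi(x)\ne0$, then the lines $\pi_+x$ and $\pi_-x$ are not reversals of each other. So there is an odd continuous function $\psi\colon\Gamma\to[-1,1]$ equal to $1$ on both. Take $l=2$ and $\beta=\psi\circ\pi_-$. Then $4n_2\cos\phi=\sigma\cdot(\psi\circ\pi_--\psi\circ\pi_+)$ is even and vanishes at $x$. The formal solution is odd, and at $x$
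$$
u_2=Q+O(\eps),\qquad u_2(V)=-\sigma+O(\eps)\ne0 .
$$
This proves (b), and with it Theorem~\ref{thm_inf}.\qed

\end{document}
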